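\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vP}{\vec{P}}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\op}{{\rm op}}
\newcommand{\tr}{{\rm tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Dimension-free Boundedness of Metric Tangent Cones\\ of Density above One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

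\begin{abstract}
We show that a singularity of a non-collapsed polarized limit of K\"ahler-Einstein manifolds with volume density at least $\frac12+\epsilon$ has multiplicity and embedding codimension bounded in terms of $\epsilon$ alone, whatever its dimension. The same holds for Calabi-Yau cones, for which the threshold $\frac12$ is optimal. If the singular locus has large codimension, the singularity is a complete intersection of at most two equations. In particular, in large dimensions the sphere and the Stiefel manifold are the only Sasaki-Einstein manifolds with at least $4/e^2$ times the volume of the round sphere, and this constant cannot be lowered.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties in this paper are complex. Let $M_\infty$ be a non-collapsed polarized Gromov-Hausdorff limit of $n$-dimensional K\"ahler-Einstein manifolds as in \cite{DS17}, for instance a limit of Fano manifolds. Donaldson and Sun proved that the metric tangent cone $C$ at a point $x\in M_\infty$ is a unique affine variety. Li, Wang and Xu \cite{LWX21}, building on \cite{LX18}, proved that $C$ is determined by the algebraic germ of $x$. The next problem is to say which cones, and hence which singularities, occur. They are ordered by the volume density
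\[
\theta=\lim_{r\to0}\frac{{\rm Vol}\,B(x,r)}{{\rm Vol}\,B_{\bC^n}(0,r)}=\frac{\hvol(x,M_\infty)}{n^n}\in(0,1],
\]
where $\hvol$ is the local volume of \cite{Li18}; see \cite{HS17,LX18} for the equality.

In a fixed dimension, K-semistable Fano cones with $\theta\ge\epsilon$ are bounded \cite{XZ24,HLQ24}. These bounds depend on $n$. In arbitrary dimension, the gap conjecture of Spotti and Sun \cite{SS17} was recently proved in \cite{OAI26}: a singular point has $\theta\le 2(1-1/n)^n$, with equality only for the ordinary double point. The case of complete intersections was proved earlier in \cite{Liu22}, and a global analogue in \cite{LM25}. The gap theorem identifies the singularity of largest density. Here we prove a structure theorem, uniform in the dimension, for every range of densities that stays above $\frac12$.

\subsection{Main results}

We work with Calabi-Yau cones in the sense of Definition \ref{d-cone}. They include all metric tangent cones of the spaces $M_\infty$, and the cones over all compact Sasaki-Einstein manifolds. In the next two theorems, $x\in X$ is {\em either the vertex of a Calabi-Yau cone or a point of some $M_\infty$}. We write $n$ for its dimension, $\theta$ for its density and $C$ for its metric tangent cone.

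\begin{thm}[Dimension-free boundedness]\label{t-bounded}
For every $\epsilon>0$ there is an integer $N$, depending only on $\epsilon$, such that if $\theta\ge\frac12+\epsilon$, then $\mult_xX\le N$ and the embedding dimension of $x\in X$ is at most $n+N$.
\end{thm}

Thus all these germs, in all dimensions, are finite flat covers of a smooth germ of degree at most $N$. The number $\frac12$ is optimal for Calabi-Yau cones, because $\bC^n/\{\pm1\}$ has density $\frac12$ and multiplicity $2^{n-1}$.

Let $Q_k=\{z_0^2+\dots+z_k^2=0\}\subset\bC^{k+1}$, with its standard Ricci-flat cone metric.

\begin{thm}[Complete intersections]\label{t-ci}
For every $\epsilon>0$ there is an integer $N'$, depending only on $\epsilon$, with the following property. Assume that $\theta\ge\frac12+\epsilon$, that $x$ is singular, and that the singular locus of $X$ has codimension at least $N'$ at $x$. Then $x\in X$ is a complete intersection of codimension at most two. If moreover $\theta\ge 4/e^2$, then $x\in X$ is a hypersurface double point and $C\cong Q_k\times\bC^{n-k}$ for some $k\ge3$.
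\end{thm}

\begin{cor}[Sasaki-Einstein manifolds of large volume]\label{c-SE}
For all large $n$, a compact Sasaki-Einstein manifold $Y^{2n-1}$ with ${\rm Vol}(Y)\ge \frac4{e^2}{\rm Vol}(S^{2n-1})$ is the round sphere or the Stiefel manifold $SO(n+1)/SO(n-1)$ with its homogeneous Sasaki-Einstein metric.
\end{cor}

The constant $4/e^2=0.541\ldots$ cannot be lowered. Smooth intersections of two quadrics are K\"ahler-Einstein \cite{AGP06}, and the cones over them have density $4(1-2/n)^n$.

The main step is to find holomorphic functions on the cone that are almost linear coordinates. Write $\cO(C)=\bigoplus_\lambda R_\lambda$, where the elements of $R_\lambda$ are homogeneous of degree $\lambda$ in the distance to the vertex. Every positive degree is at least $1$.

\begin{thm}[Functions of subquadratic growth]\label{t-degrees}
For every $\epsilon\in(0,1)$ there is a constant $N''$, depending only on $\epsilon$, with the following property. Let $C$ be an $n$-dimensional Calabi-Yau cone, and let $\lambda_1\le\dots\le\lambda_K$ be the degrees of a homogeneous basis of $V=\bigoplus_{0<\lambda\le2-\epsilon}R_\lambda$.
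\begin{enumerate}
\item[(1)] If $\theta\ge\epsilon$, then $\sum_{i=1}^K(\lambda_i-1)\le N''$ and $K\le n+N''$.
\item[(2)] If $\theta\ge\frac12+2\epsilon$, then $K\ge n$, and the common zero set of $V$ has dimension at most $N''$.
\end{enumerate}
\end{thm}

Let us describe the proof. Equip $C$ with the Gaussian measure. We show that the mean square holonomy along Brownian paths of bounded duration, summed over {\em all} $2n$ tangent directions, is bounded in terms of $\log(1/\theta)$. So the Poincar\'e inequality for functions holds also for tuples of vector fields, up to an error that involves only the operator norm of the tuple. For tuples of gradients this gives (1).

For (2), we observe that when $\theta>\frac12$, the square of the positive part of any Busemann function has Rayleigh quotient less than $2$. An argument of Borsuk-Ulam type for the Reeb action then gives the two estimates. Finally, we remove the remaining common zeros with functions of bounded degree, using subadjunction and a theorem of Birkar. Only the dimension of the zero set enters this last step, which is why $n$ disappears.

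Several ideas come from other settings. Poincar\'e inequalities and Fisher information for heat kernel measures are central in \cite{HN14,Bam20}. The last step follows the method of \cite{Kol93,HM06}. Theorems \ref{t-bounded} and \ref{t-ci} are analogous to the bound for codimension in terms of entropy in \cite{CM20}, and to the results around Stillman's conjecture in \cite{AH20,ESS21}. We use neither these three papers nor \cite{OAI26}.

\begin{rem}
Our bounds do not stay finite as $\epsilon\to0$, and we do not know whether $\theta>\frac12$ suffices in Theorem \ref{t-bounded}. The proofs apply to any klt germ whose K-polystable degeneration satisfies Definition \ref{d-cone}. In view of \cite{GSS26} one expects this to hold always, but we do not prove it.
\end{rem}

The paper is arranged as follows. Section \ref{s-prelim} collects the background. Section \ref{s-upper} proves Theorem \ref{t-degrees}(1), and Section \ref{s-lower} proves Theorem \ref{t-degrees}(2). In Section \ref{s-final} we construct the remaining functions and deduce the other results.

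\bigskip
\noindent{\bf Notation and Conventions:} We assume $n\ge2$ and put $m=2n$. For a linear map, $|\cdot|$ is the Hilbert-Schmidt norm and $|\cdot|_\op$ is the operator norm. We write $s_+=\max(s,0)$. No constant depends on $n$.

\section{Preliminaries}\label{s-prelim}

\subsection{Calabi-Yau cones and normalized volumes}

We refer to \cite[Section 2]{LWX21} for Fano cone singularities and their K-stability.

\begin{defn}\label{d-cone}
A Calabi-Yau cone is a Fano cone singularity $(C={\rm Spec}\,R,\xi)$ without boundary, with vertex $o$, together with a Ricci-flat K\"ahler cone metric on $C^\reg$ with Reeb vector $\xi$, such that:
\begin{enumerate}
\item[(1)] the metric completion of $C^\reg$ is homeomorphic to $C$, and is a non-collapsed ${\rm RCD}(0,m)$ space for the Riemannian volume $dV$;
\item[(2)] $C\setminus C^\reg$ has Hausdorff dimension at most $m-4$.
\end{enumerate}
\end{defn}

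Tangent cones of $M_\infty$ are of this kind by Cheeger-Colding theory and \cite{DS17}. Cones over compact Sasaki-Einstein manifolds are of this kind by \cite{Ket15}.

Let $r$ be the distance to $o$, and let $Y=\{r=1\}$ be the link. The Reeb flow generates a compact torus $\bT$ of holomorphic isometries. For $f\in R$, $\deg f$ is the largest degree of a homogeneous component of $f$. By \cite{DS17,HS17,LX18,LWX21}, the cone $C$ is K-polystable, the log discrepancy of $\xi$ is $A(\xi)=n$, and
\begin{equation}\label{e-volume}
\theta=\lim_{s\to\infty}\frac{n!}{s^n}\dim\{f\in R:\deg f\le s\}.
\end{equation}

For any $n$-dimensional klt germ we call $\hvol/n^n$ its density. It is lower semicontinuous in $\bQ$-Gorenstein families \cite{BL21}. The minimizer of the normalized volume is unique up to scaling \cite{XZ21}. For $x\in X$ as in the introduction, the minimizer degenerates $X$ to a K-semistable cone, and $C$ is the unique K-polystable degeneration of that cone \cite[Theorems 1.1 and 1.2]{LWX21}.

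\subsection{The Gaussian measure}\label{ss-gauss}

Let $\cH_\tau(x,y)$ be the heat kernel of $\Delta$ on $C$. The Gaussian measure is the probability measure
\[
\mu=\cH_{1/2}(o,\cdot)\,dV=\theta^{-1}(2\pi)^{-n}e^{-r^2/2}\,dV .
\]
Norms $\|\cdot\|_p$ refer to $\mu$, and $\|\cdot\|=\|\cdot\|_2$. Let $L=\Delta-r\partial_r$ and $P_t=e^{tL}$. The symmetric kernel $p_t$ of $P_t$ with respect to $\mu$ is given by Mehler's formula
\[
\nu_{x,t}:=p_t(x,\cdot)\mu=\cH_\tau(e^{-t}x,\cdot)\,dV,\qquad 2\tau=1-e^{-2t}.
\]

We use the following standard consequences of the RCD condition; see \cite{AGS14,BGL14,Jia15,JLZ16,LiH16}. For positive times the heat kernel is positive and locally Lipschitz, and
\begin{gather}
\cH_\tau(x,y)\ge(4\pi\tau)^{-n}e^{-d(x,y)^2/4\tau},\qquad \int d(x,\cdot)^2\,\cH_\tau(x,\cdot)\,dV\le2m\tau,\label{e-CY}\\
(e^{2t}-1)|\nabla P_tf|^2(x)\le{\rm Var}_{\nu_{x,t}}(f)\le\int|\nabla f|^2d\nu_{x,t},\label{e-poincare}\\
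\int g\,\cH_{1/2}(x,\cdot)\,dV\le e^{\frac{r(x)^2}{2(p-1)}}\|g\|_p\qquad(g\ge0,\ p>1).\label{e-harnack}
\end{gather}
The last inequality is Wang's Harnack inequality. The second inequality in \eqref{e-poincare} also holds for the measures $\cH_{1/2}(x,\cdot)dV$, and in particular for $\mu$. Finally $P_t$ is hypercontractive: $\|P_tg\|_{1+e^{2t}}\le\|g\|$.

By Definition \ref{d-cone}(2), the singular set has zero capacity. So there are Lipschitz cutoff functions $0\le\phi_i\le1$ which vanish near the singular set, converge to $1$ on $C^\reg$, and have Dirichlet energy tending to $0$ on bounded sets. At infinity we use radial cutoffs $\psi(r/i)$. Both their gradients and their images under $L$ are bounded uniformly in $i$.

The spectrum of $-L$ is discrete. By separation of variables, a basis of eigenfunctions consists of homogeneous harmonic functions times Laguerre polynomials in $r^2/2$. If these have degrees $\lambda$ and $j$, the eigenvalue is $\lambda+2j$. By the Lichnerowicz inequality on $Y$, either $\lambda=0$ or $\lambda\ge1$. Eigenfunctions are locally Lipschitz, with gradients of polynomial growth.

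Let $\vP_t=e^{-t\nabla^*\nabla}$ be the semigroup on vector fields on $C^\reg$. Here the adjoint is taken with respect to $\mu$, and we use the Friedrichs extension. Kato's inequality gives $|\vP_t\alpha|\le P_t|\alpha|$ (see \cite{Gun17}). So there are linear maps $\Phi_t(x,y)\colon T_yC\to T_xC$, smooth in $x,y\in C^\reg$, with
\[
\vP_t\alpha(x)=\int\Phi_t(x,y)\alpha(y)\,d\nu_{x,t}(y),\qquad |\Phi_t|_\op\le1 .
\]

\begin{lem}\label{l-eigen}
\begin{enumerate}
\item[(1)] If $-Lf=\lambda f$, then $\vP_t\nabla f=e^{-(\lambda-1)t}\nabla f$ and $\|\nabla^2f\|^2=(\lambda-1)\|\nabla f\|^2$. Consequently $\nabla P_t=e^{-t}\vP_t\nabla$ on $W^{1,2}(\mu)$.
\item[(2)] If $f$ is a sum of eigenfunctions with eigenvalues at most $1+\eta$, then for $p\ge2$,
\[\|\nabla f\|_p\le(p-1)^{\eta/2}\|\nabla f\|.\]
\item[(3)] For $0<\lambda<2$, the real eigenspace of $-L$ with eigenvalue $\lambda$ is ${\rm Re}\,R_\lambda$.
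\end{enumerate}
\end{lem}

Part (3) is known from \cite{CH13,HS17,Chi24}. We include the short argument.

\begin{proof}
(1) Since ${\rm Ric}+\nabla^2(r^2/2)=g$, the Bochner formula gives $\nabla^*\nabla(\nabla f)=(\lambda-1)\nabla f$ on $C^\reg$. Pair this with $\nabla f$ times the square of a cutoff. As $\nabla f$ is locally bounded on $C$, this shows that $\nabla f$ is in the form domain of the Friedrichs extension. So it is an eigenvector. The last assertion follows by expanding in eigenfunctions.

(2) Let $e^{2t}=p-1$. By (1), $\nabla f=\vP_t\alpha$ with $\|\alpha\|\le e^{\eta t}\|\nabla f\|$. Apply Kato's inequality and hypercontractivity.

(3) The eigenspace consists of the homogeneous harmonic functions of degree $\lambda$, so it contains ${\rm Re}\,R_\lambda$. Its complexification is spanned by functions $f$ with $(Jr\partial_r)f=\sqrt{-1}\chi f$, $\chi\in\bR$. After conjugation we may assume $\chi\ge0$. On functions, the weighted $\bar\partial$-Laplacian is $\Box=\frac12(-L+\sqrt{-1}Jr\partial_r)$. So $\Box f=bf$ with $b=(\lambda-\chi)/2<1$. On $(0,1)$-forms, the Bochner-Kodaira formula reads $\Box=\bar\nabla^*\bar\nabla+1$. For a compactly supported cutoff $\phi$ we get
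\[(1-b)\|\phi\,\bar\partial f\|^2\le\int|\nabla\phi|^2|\bar\partial f|^2d\mu .\]
Hence $\bar\partial f=0$ on $C^\reg$, and $f\in R_\lambda$ by normality.
\end{proof}

\section{Degrees of subquadratic functions}\label{s-upper}

In this section the density is arbitrary. We first bound the holonomy, then deduce a Poincar\'e inequality for vector fields, and finally apply it to gradients.

\subsection{The density controls the holonomy}

For a function $F(x,y)$ at time $t$, write $\bE F=\iint Fp_t\,d\mu\,d\mu$. The map $\Phi_t(x,y)$ can be viewed as the average of the parallel transports along diffusion paths from $y$ to $x$. We measure its failure to be an isometry by
\[
a(t)=m-\bE|\Phi_t|^2\ge0 .
\]

\begin{prop}\label{p-holonomy}
For $0<t_1<t_2$ we have $a(t_2)-a(t_1)\ge2\int_{t_1}^{t_2}\bE|\nabla_y\Phi_t|^2dt$. For every $T>0$,
\[
a(T)\le4e^{2T}\log(1/\theta).
\]
\end{prop}

\begin{proof}
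Put $\ell=\log p_t(x,y)$ and $I(t)=\bE|\nabla_x\ell|^2=\bE|\nabla_y\ell|^2>0$. By duality, the first inequality in \eqref{e-poincare} gives $\int\langle\nabla_x\ell,v\rangle^2d\nu_{x,t}\le(e^{2t}-1)^{-1}$ for each unit vector $v\in T_xC$. Thus
\begin{equation}\label{e-fisher}
I(t)\le\frac m{e^{2t}-1}.
\end{equation}

Fix $x\in C^\reg$, and let $U(t,y)$ be either $\Phi_t(x,y)$ or $\nabla_x\ell$. In both cases $p_tU$ solves the weighted heat equation in $(t,y)$. Therefore on $C^\reg$,
\[
(\partial_t-L)(p_t|U|^2)=-2p_t|\nabla_yU|^2 .
\]
Integrate this against $\phi_i^2\,\psi(r/j)$. The functions $|U|$, $p_t$ and $|\nabla p_t|$ are locally bounded on $C$. So the terms containing $\nabla\phi_i$ are bounded by an arbitrarily small multiple of the integral of $\phi_i^2\psi\,p_t|\nabla_yU|^2$, plus a quantity tending to $0$ as $i\to\infty$. The term containing $L\psi$ tends to $0$ as $j\to\infty$, because $p_t|U|^2$ is integrable. After integration in $x$ we obtain the first assertion. We also find that $I$ is non-increasing and that, for almost every $t$,
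\begin{equation}\label{e-dissipation}
-I'(t)\ge2\,\bE|\nabla_y\nabla_x\ell|^2 .
\end{equation}

By Lemma \ref{l-eigen}(1), a compactly supported Lipschitz function $f$ on $C^\reg$ satisfies
\[
\int f\,\nabla_x\ell\,d\nu_{x,t}=e^{-t}\int\Phi_t\nabla f\,d\nu_{x,t}.
\]
Using cutoffs, this extends to every $f$ which is smooth on $C^\reg$, locally bounded on $C$, and has $f,\nabla f\in L^2(\nu_{x,t})$. For almost every $(x,t)$ we may therefore take for $f$ the components of $\nabla_x\ell$. Take the trace, integrate in $x$, and use Cauchy-Schwarz and \eqref{e-dissipation}. We get
\[
I^2\le e^{-2t}(m-a)\cdot\frac{-I'}2,\qquad\text{that is,}\qquad\Big(\frac1I\Big)'\ge\frac{2e^{2t}}{m-a(t)} .
\]
Since $a$ and $1/I$ are non-decreasing, this and \eqref{e-fisher} give for $t\ge T$
\[
\frac1{I(t)}\ge\frac{e^{2T}-1}m+\frac{e^{2t}-e^{2T}}{m-a(T)} .
\]
By the convexity of $s\mapsto1/s$,
\begin{equation}\label{e-fisher2}
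I(t)\le\frac m{e^{2t}-1}-a(T)\frac{e^{2t}-e^{2T}}{(e^{2t}-1)^2}\le\frac m{e^{2t}-1}-a(T)\big(e^{-2t}-e^{2T-4t}\big).
\end{equation}

The entropy of $\nu_{x,t}$ relative to $\mu$ tends to $0$ as $t\to\infty$, and its derivative is minus the Fisher information \cite{AGS14}. Hence \eqref{e-fisher2} gives
\[
\bE\log p_T=\int_T^\infty I\,dt\le-n\log(1-e^{-2T})-\tfrac14e^{-2T}a(T).
\]
On the other hand, let $2\tau=1-e^{-2T}$. By Mehler's formula, \eqref{e-CY}, and $\int r^2d\mu=m$,
\[
\bE\log p_T\ge\log\theta-n\log(2\tau)+\bE\Big(\frac{r(y)^2}2-\frac{d(e^{-T}x,y)^2}{4\tau}\Big)\ge\log\theta-n\log(1-e^{-2T}).
\]
When we compare the two estimates, the terms containing $n$ cancel.
\end{proof}

\subsection{A Poincar\'e inequality for vector fields}

We regard a $K$-tuple of vector fields as a bundle map $\Pi\colon\bR^K\to TC^\reg$, and put
\[
\cQ_t(\Pi)=\|\Pi\|^2-\|\vP_t\Pi\|^2 .
\]
This quadratic form is non-decreasing in $t$, and $0\le\cQ_t(\Pi)\le\|\Pi\|^2$.

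\begin{prop}\label{p-poincare}
Let $T>0$ and $0<\delta\le1$, and put $\kappa=8\delta^{-1}e^{2T+2}\log(1/\theta)$. If $\Pi$ is locally Lipschitz and $|\Pi|_\op\le\rho$ everywhere, then
\[
\cQ_T(\Pi)\le(1+\delta)\|\nabla\Pi\|^2+\kappa\rho^2 .
\]
\end{prop}

\begin{proof}
Put $a=a(T+1)$. By Proposition \ref{p-holonomy}, there is $t\in[T,T+1]$ with $\bE|\nabla_y\Phi_t|^2\le a/2$. For fixed $x$, the function $F(y)=\Phi_t(x,y)\Pi(y)$ is bounded and takes values in the fixed Euclidean space ${\rm Hom}(\bR^K,T_xC)$. Its mean with respect to $\nu_{x,t}$ is $\vP_t\Pi(x)$. Since $1-\Phi_t^*\Phi_t\ge0$, we have
\[
|F|^2\ge|\Pi|^2-\rho^2(m-|\Phi_t|^2),\qquad|\nabla F|\le|\nabla\Pi|+\rho|\nabla_y\Phi_t| .
\]
Apply the Poincar\'e inequality \eqref{e-poincare} to the components of $F$, and integrate in $x$. This gives
\[
\cQ_T(\Pi)\le\cQ_t(\Pi)\le\rho^2a+(1+\delta)\|\nabla\Pi\|^2+(1+\delta^{-1})\rho^2a/2 .
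\]
The coefficient of $\rho^2$ is at most $2a/\delta\le\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{t-degrees}(1)}

By Lemma \ref{l-eigen}(3) we may work with real eigenfunctions, which counts each degree twice. Let $f_1,\dots,f_k$ be orthonormal real eigenfunctions with eigenvalues $1+\eta_i$. Put $G=(\nabla f_i/\sqrt{1+\eta_i})_{i\le k}$ and $c=\sum\eta_i$. By Lemma \ref{l-eigen}(1),
\[
\int G^*G\,d\mu=1,\qquad\|\nabla G\|^2=c,\qquad\cQ_T(G)=\sum_i(1-e^{-2T\eta_i}).
\]
Let $\Pi$ be obtained from $G$ by replacing each singular value $s$ by $\min(s,\rho)$. This is the nearest point projection onto the convex set $\{|\cdot|_\op\le\rho\}$. It is $1$-Lipschitz and commutes with parallel transport, so $|\nabla\Pi|\le|\nabla G|$. Proposition \ref{p-poincare} gives
\begin{equation}\label{e-main}
\cQ_T(G)^{1/2}\le\big((1+\delta)c+\kappa\rho^2\big)^{1/2}+\|G-\Pi\| .
\end{equation}
We apply this to two groups of eigenfunctions.

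\medskip
\noindent{\em Eigenfunctions with $0\le\eta_i\le1/100$.} Let $S=(G^*G)^{1/2}$ and $\bar S=\int S\,d\mu$. Then $0\le\bar S\le1$, since $\bar S^2\le\int S^2d\mu=1$. The Araki-Yamagami inequality \cite{AY81} says that $G\mapsto(G^*G)^{1/2}$ is $\sqrt2$-Lipschitz in the Hilbert-Schmidt norm. So the Poincar\'e inequality for $\mu$ gives
\[
\tr(1-\bar S^2)=\|S-\bar S\|^2\le2c .
\]
Take $\rho=\delta=1$ and $T=10$. Pointwise, $|G-\Pi|$ equals the distance from $S$ to $\{|\cdot|_\op\le1\}$, which contains $\bar S$. Hence $\|G-\Pi\|^2\le2c$. In this range $1-e^{-20\eta_i}\ge18\eta_i$, so \eqref{e-main} yields
\[18c\le2(2c+\kappa)+4c .\]
Thus $c\le\kappa/5$.

To bound $k$, choose a point where $|S-\bar S|^2\le2c$, and let $P$ be the orthogonal projection onto $\ker S$ at that point. Since $S$ has rank at most $m$,
\[
k-m\le\tr P=\tr\big(P(1-\bar S^2)\big)+|(\bar S-S)P|^2\le4c .
\]

\medskip
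\noindent{\em Eigenfunctions with $1/100<\eta_i\le1-\epsilon$.} We show that their number $k$ is bounded. Assume $k\ge2$. By Lemma \ref{l-eigen}(2), $\|Gv\|_k\le k^{(1-\epsilon)/2}$ for each unit vector $v\in\bR^k$. The unit sphere has a $\frac12$-net with at most $5^k$ points, and $|G|_\op$ is at most twice the maximum of $|Gv|$ over this net. With $\rho=20k^{(1-\epsilon)/2}$ we get $\int|G|_\op^kd\mu\le(\rho/2)^k$. Therefore
\[
\|G-\Pi\|^2\le k\rho^2\int(|G|_\op/\rho)^kd\mu\le400k^22^{-k}\le450 .
\]
Take $\delta=\epsilon$, and choose $T$ with $e^{-T/50}=\epsilon^2/2$. Since $c\le(1-\epsilon)k$, \eqref{e-main} becomes
\[
\big((1-\epsilon^2/2)k\big)^{1/2}\le\big((1-\epsilon^2)k+400\kappa k^{1-\epsilon}\big)^{1/2}+22 .
\]
This bounds $k$ in terms of $\epsilon$. The two groups together give Theorem \ref{t-degrees}(1). \qed

\section{Cones of density above one half}\label{s-lower}

In this section we prove Theorem \ref{t-degrees}(2). We assume $\theta\ge\frac12+2\epsilon$, and fix a basis $z_1,\dots,z_K$ of $V$ consisting of weight vectors for $\bT$.

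\subsection{Busemann functions and the Reeb action}

For $x\in Y$, define functions on $C$ by
\[
b_x(ry)=r\cos d_Y(x,y)\quad(y\in Y),\qquad h_x=(b_x)_+^2 .
\]
The function $b_x$ is the Busemann function of the ray through $x$, so it is $1$-Lipschitz.

\begin{lem}\label{l-rayleigh}
For every $x\in Y$, the projection of $h_x$ onto ${\rm Re}\,V$ in $L^2(\mu)$ has squared norm at least $\epsilon/4$. Moreover $\|(b_x)_+\|_4^4\le3$.
\end{lem}

\begin{proof}
Under $\mu$, the variables $r$ and $d_Y(x,\cdot)$ are independent, and $r$ has the same law as on $\bR^m$. By the Bishop-Gromov inequality on $Y$, the law of $d_Y(x,\cdot)$ has a non-increasing density, at most $1/\theta$, with respect to the corresponding law on the round sphere.

Put $u=\int(b_x)_+^2d\mu$ and $v=\int(b_x)_+^4d\mu$. On $\bR^m$ these equal $\frac12$ and $\frac32$. The bound on the density gives $u\le1/(2\theta)$ and $v\le3/(2\theta)\le3$. The function $\cos_+^2$ is also non-increasing on $[0,\pi]$. So Chebyshev's integral inequality gives $u\ge\frac12$ and $v\ge3u$. Thus
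\[
{\rm Var}_\mu(h_x)=v-u^2\ge u\Big(3-\frac1{2\theta}\Big)\ge1,\qquad
\frac{\|\nabla h_x\|^2}{{\rm Var}_\mu(h_x)}\le\frac4{3-\frac1{2\theta}}\le2-\frac{8\epsilon}5 .
\]
Hence the eigenvalues in $(0,2-\epsilon]$ carry a fraction at least $1-\frac{2-8\epsilon/5}{2-\epsilon}\ge\epsilon/4$ of the variance. Now use Lemma \ref{l-eigen}(3).
\end{proof}

It follows that
\[
\Psi\colon Y\to\bC^K\setminus\{0\},\qquad\Psi(x)=\Big(\int h_xz_j\,d\mu\Big)_{j\le K},
\]
is a well-defined, continuous, $\bT$-equivariant map. Looking at a non-zero coordinate of $\Psi(x)$, we obtain:

\begin{cor}\label{c-stabilizer}
The stabilizer in $\bT$ of any point of $C\setminus\{o\}$ fixes a weight vector of $R$ whose degree lies in $(0,2)$.
\end{cor}

\begin{lem}\label{l-BU}
Let $Z\subset C$ be a closed $\bT$-invariant algebraic subset. If some $k$ coordinates of $\Psi$ have no common zero on $Z\cap Y$, then $\dim Z\le k$.
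\end{lem}

\begin{proof}
Choose a circle in $\bT$ generated by a rational Reeb vector. It acts on $Z\cap Y$ with finite stabilizers. The quotient is projective of dimension $\dim Z-1$, and the weight one character defines an ample rational cohomology class $\omega$ on it. The $k$ coordinates have positive weights $w_1,\dots,w_k$. They form a nowhere vanishing continuous section of the associated sum of orbifold line bundles. So its Euler class $w_1\cdots w_k\,\omega^k$ vanishes, and $k>\dim Z-1$.
\end{proof}

Taking $Z=C$ gives $K\ge n$.

\subsection{The common zero set}

The map $\Psi$ need not agree with $(z_1,\dots,z_K)$. We can nevertheless compare them in degrees close to $1$.

\begin{lem}\label{l-light}
For every $\delta>0$ there is $\eta>0$, depending only on $\delta$ and $\epsilon$, with the following property. If all functions in $V$ vanish at $x\in Y$, then the projection of $h_x$ onto $\bigoplus_{1\le\lambda\le1+\eta}{\rm Re}\,R_\lambda$ has norm at most $\delta$.
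\end{lem}

\begin{proof}
We take $\eta\le1-\epsilon$. We may assume that the projection is non-zero. Let $f$ be the projection divided by its norm, and put $b=b_x$ and $\alpha=\langle\nabla b,\nabla f\rangle$. Since all the eigenvalues involved are at least $1$, the norm of the projection is at most
\[
\int\langle\nabla h_x,\nabla f\rangle d\mu=2\int b_+\alpha\,d\mu\le2\|b_+\|_4\,\|\alpha\|^{1/2}\|\alpha\|_1^{1/2}.
\]
We have $\|b_+\|_4^4\le3$ and $\|\alpha\|\le\sqrt2$. So it suffices to make $\|\alpha\|_1$ small.

For almost every $y\in C$, the point $y/r(y)$ is joined to $x$ by a unique minimizing geodesic of $Y$, of length less than $\pi$. The cone over this geodesic is a flat convex sector. In that sector put $\gamma_t(y)=y+tx$ for $t\ge0$. This is a geodesic ray with initial velocity $\nabla b$.

The map $\gamma_t$ is the limit, as $s\to\infty$, of the geodesic contractions towards $sx$ with ratio $1-t/s$. So the measure contraction property gives $(\gamma_t)_*dV\le dV$. Let $\sigma_t=\cH_{1/2}(tx,\cdot)dV$. Since $r(y)=d(\gamma_t(y),tx)$, \eqref{e-CY} gives
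\begin{equation}\label{e-flow}
(\gamma_t)_*\mu\le\theta^{-1}(2\pi)^{-n}e^{-d(\cdot,tx)^2/2}dV\le2\sigma_t .
\end{equation}
Almost every one of these rays avoids the singular set. Indeed, the integral of $|\nabla\phi_i|$ along bounded segments of the rays tends to $0$ in mean on bounded sets, while it is at least $\phi_i(y)$ along a segment from $y$ that meets the singular set. Taylor's formula along the rays now gives
\begin{equation}\label{e-taylor}
\|\alpha\|_1\le\frac{\|f\|+\|f\circ\gamma_t\|}t+\int_0^t\big\|\,|\nabla^2f|\circ\gamma_s\big\|_1\,ds .
\end{equation}

The function $f$ is harmonic and vanishes on the ray through $x$. So $\int f\,d\sigma_t=f(tx)=0$. Use the Poincar\'e inequality for $\sigma_t$, then \eqref{e-harnack} with $p=1+t^2$, then Lemma \ref{l-eigen}(2):
\[
\int f^2d\sigma_t\le\int|\nabla f|^2d\sigma_t\le e^{1/2}\|\nabla f\|_{2p}^2\le e^{1/2}(1+\eta)(1+2t^2)^\eta .
\]
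This is at most $2$ if $\eta$ is small in terms of $t$. Then $\|f\circ\gamma_t\|\le2$ by \eqref{e-flow}. Also $\|\nabla^2f\|^2\le2\eta$. By \eqref{e-flow} and by \eqref{e-harnack} with $p=2$, the inequality \eqref{e-taylor} becomes
\[
\|\alpha\|_1\le\frac3t+2te^{t^2/2}\sqrt{2\eta}.
\]
Choose $t$ large, and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-degrees}(2)]
We have seen that $K\ge n$. Let $Z$ be the common zero set of $V$. Take $\eta$ from Lemma \ref{l-light} with $\delta^2<\epsilon/4$. By Lemma \ref{l-rayleigh}, the coordinates of $\Psi$ of degree greater than $1+\eta$ have no common zero on $Z\cap Y$. Their number is at most $\eta^{-1}\sum(\lambda_i-1)$, which is bounded by part (1). So Lemma \ref{l-BU} bounds $\dim Z$.
\end{proof}

\section{Bounded multiplicity and complete intersections}\label{s-final}

We first construct functions of bounded degree that do not vanish on a given component of the zero set. We then finish the proofs.

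\subsection{Functions of bounded degree}

The Reeb vector may be irrational, or rational with a large denominator. The following theorem allows us to ignore denominators.

\begin{thm}[{\cite[Theorem 1.1]{Bir23}}]\label{t-birkar}
For each $d$ there is an integer $m_0$ with the following property. Let $W$ be a $\bQ$-factorial terminal projective variety of dimension $d$. Let $M$ be an effective, nef and big $\bQ$-divisor on $W$ whose non-zero coefficients are at least $1/3$. If $M-K_W$ is pseudo-effective, then $|\lfloor m_0M\rfloor|$ defines a birational map.
\end{thm}

\begin{prop}\label{p-free}
Let $C$ be a Calabi-Yau cone with $\theta>\frac12$, and let $1\le d<n$. Let $y_1,\dots,y_{n-d}\in R$ be functions, not necessarily homogeneous, with $\sum\deg y_i\le n+c$. Let $Z$ be a $d$-dimensional irreducible component of their zero set. Then some function in $R$, of degree bounded in terms of $d$ and $c$, is non-constant on $Z$.
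\end{prop}

\begin{proof}
{\em Step 1: Compactification.} Choose a rational Reeb vector $\xi'$ with $A(\xi')=n$, so close to $\xi$ that the degree of every weight vector changes by a factor in $[1-\frac1n,1+\frac1n]$. From now on degrees are taken with respect to $\xi'$. We replace $c$ by a positive integer at least $2c+1$, so that the hypothesis still holds.

Write $\xi'=\zeta/q$ with $\zeta$ primitive and integral. Grade $R$ by $\zeta$, and adjoin a variable $u$ of weight one. Put
\[
\bar C={\rm Proj}\,R[u],\qquad D=\{u=0\},\qquad H=qD .
\]
Then $\bar C$ is klt, $\bar C\setminus D=C$, $H$ is ample, and $K_{\bar C}+D\sim_\bQ-nH$. The sections of $\lfloor sH\rfloor$ are the functions of degree at most $s$.

By Corollary \ref{c-stabilizer}, the stabilizers of $\zeta(\bC^*)$ on $C\setminus\{o\}$ have order at most $3q$. So the Cartier index of $D$ at each point is at most $3q$. Therefore the pull-back of $H$ to any normal variety not mapping into $D$ has all its non-zero coefficients at least $1/3$.

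\medskip
{\em Step 2: Subadjunction.} Put $s_i=\deg y_i$. For $a$ large and divisible, the functions $y_i^{a/s_i}$ span a linear system $\mathfrak d\subset|aH|$. Near the generic point of $Z$, its base locus is $Z$.

Add to the $y_i$ another $d$ functions that are algebraically independent on $Z$. The resulting map $C\to\bC^n$ is quasi-finite at the generic point of $Z$. So the monomial valuation with weights $(s_1,\dots,s_{n-d},0,\dots,0)$ has an extension $w$ with center $Z$. We have $w(\mathfrak d)=a$, and $A_C(w)\le\sum s_i$ by the ramification formula. Thus the log canonical threshold of $\mathfrak d$ at the generic point of $Z$ is at most $(n+c)/a$.

Take the corresponding multiple of a general member of $\mathfrak d$, and apply tie-breaking \cite[Section 8.7]{Kol07}. We obtain an effective $\bQ$-divisor $B\sim_\bQ sH$ with $s\le n+c+1$ such that, near the generic point of $Z$, the pair $(\bar C,B)$ is log canonical and has a unique log canonical place $E$. The center of $E$ is the closure $\bar Z$.

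Let $Z^\nu$ be the normalization of $\bar Z$. Kawamata's subadjunction for such a center \cite[Theorem 8.6.1]{Kol07} gives
\[
(K_{\bar C}+B+H)|_{Z^\nu}\sim_\bQ K_{Z^\nu}+\Delta,\qquad\Delta\ge0 .
\]
Let $\pi\colon W\to Z^\nu$ be a relative minimal model of a resolution \cite{BCHM10}. Then $W$ is $\bQ$-factorial and terminal, and $K_W$ is $\pi$-nef. By the negativity lemma, $\pi^*(K_{Z^\nu}+\Delta)-K_W\ge0$. So, for $M=(c+2)H|_W$, the divisor $M-K_W$ is pseudo-effective. By Step 1 and Theorem \ref{t-birkar}, $|\lfloor m_0M\rfloor|$ is birational, where $m_0$ depends only on $d$.

\medskip
{\em Step 3: Separating two points.} Choose general points $x_1,x_2\in Z$. The sections $g_i$ of $\lfloor m_0M\rfloor$ that vanish at $x_i$ have an isolated base point there. Fix a section $\sigma$ of some $a_0H$ on $\bar Z$ which lies in the conductor of $Z^\nu\to\bar Z$ and does not vanish at $x_1$ or $x_2$.

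For $l$ large and divisible, the products $\sigma(g_1g_2)^l$ are sections of $(2lm_0(c+2)+a_0)H$ on $\bar Z$. By Serre vanishing they extend to $\bar C$. Let $\mathfrak g$ be the linear system spanned by all their extensions. It contains every section vanishing on $\bar Z$, so $x_1$ and $x_2$ are isolated base points of $\mathfrak g$. Let $\Gamma$ be $(d+1)/l$ times a general member. For large $l$ we have $\Gamma\sim_\bQ s'H$ with $s'\le2(d+1)m_0(c+2)+1$.

We claim that $(\bar C,B+\Gamma)$ is not log canonical at $x_i$. On a log resolution of $(\bar C,B)$, the map $E\to\bar Z$ is smooth over $x_i$. Take a local equation of $E$, and lifts of $d$ local coordinates of $Z$ at $x_i$. Along a component of the fiber over $x_i$, form the monomial valuation in these functions with weights $(l,1,\dots,1)$. Its log discrepancy for $(\bar C,B)$ is $d$. Its value on $\mathfrak g$ is at least $l$, so its value on $\Gamma$ is at least $d+1$. This proves the claim.

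For small $\delta>0$, the boundary $B'=(1-\delta)B+\Gamma$ is still not klt at $x_1$ and $x_2$. By Bertini's theorem it is klt in punctured neighborhoods of these points. Put
\[s''=c+2+2(d+1)m_0(c+2).\]
The Weil divisor $\lfloor s''H\rfloor$ is $\bQ$-Cartier and trivial on $C$, and $\lfloor s''H\rfloor-K_{\bar C}-B'$ is ample. By Nadel vanishing, its sections separate the isolated non-klt points $x_1$ and $x_2$. So a function of degree at most $s''$ is non-constant on $Z$. Its degree with respect to $\xi$ is at most $2s''$.
\end{proof}

\subsection{Completion of the proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t-bounded}]
Here ``bounded'' means bounded in terms of $\epsilon$. We first treat the cone $C$. Apply Theorem \ref{t-degrees} with $\epsilon/2$. Let $z_1,\dots,z_K$ be a homogeneous basis of $V$, in order of increasing degree. Both $c=\sum(\lambda_i-1)$ and the dimension $k$ of the common zero set are bounded, and $k<n$.

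By Krull's theorem, the zero set of $z_1,\dots,z_{K-(n-k)+j}$ has codimension at least $j$, for $1\le j\le n-k$. Let $y_j$ be a general linear combination of these functions. Then $y_1,\dots,y_{n-k}$ cut out a set of dimension $k$, and
\[
\sum_{j\le n-k}(\deg y_j-1)\le c .
\]

For $s\ge2$, let $Z_s$ be the zero set of $\bigoplus_{0<\lambda\le s}R_\lambda$. Its dimension $d$ is at most $k$. Choose general elements $y_{n-k+1},\dots,y_{n-d}$ of this space. The zero set of $y_1,\dots,y_{n-d}$ has dimension $d$ and contains $Z_s$, and $\sum\deg y_j\le n+c+ks$. If $d\ge1$, Proposition \ref{p-free} applies to each $d$-dimensional component of $Z_s$. It gives $\dim Z_{s'}<d$ for some $s'$ bounded in terms of $\epsilon$ and $s$.

After at most $k$ steps we reach a bounded $s$ with $Z_s=\{o\}$. The functions $y_1,\dots,y_n$ are then a system of parameters at $o$, and $\prod\deg y_j\le e^cs^k$.

Let $g_1,\dots,g_p\in R$ lift a basis of $\cO_{C,o}/(y_1,\dots,y_n)$. Since $C$ is Cohen-Macaulay, they are a basis of $\widehat\cO_{C,o}$ over $\bC[[y_1,\dots,y_n]]$. So the products $g_iy^\alpha$ are linearly independent. Counting those of large degree and using \eqref{e-volume}, we get $p/\prod\deg y_j\le\theta$. Therefore
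\[
\mult_oC\le p\le\theta\prod_j\deg y_j\le e^cs^k .
\]

A point of $M_\infty$ specializes to the vertex of its tangent cone through two flat degenerations. Multiplicity is upper semicontinuous, so $\mult_xX\le\mult_oC$. Finally, Abhyankar's inequality for Cohen-Macaulay rings bounds the embedding dimension by $n+\mult_xX-1$.
\end{proof}

The next lemma is a computation of the kind used in \cite{Liu22}.

\begin{lem}\label{l-lci}
Let $x\in X$ be a singular klt complete intersection germ of density $\theta>\frac12$. Then its embedding codimension is at most two. If $\theta\ge4/e^2$, it is a hypersurface double point whose K-polystable degeneration is $Q_k\times\bC^{n-k}$ for some $k\ge3$.
\end{lem}

\begin{proof}
Let the embedding codimension be $j$. Deform the $j$ equations by general quadratic forms. This does not decrease the density. The blow-up of the deformed point has log discrepancy $n-j>0$ and volume $2^j$. So
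\[\theta\le2^j(1-j/n)^n<(2/e)^j .\]
Hence $j\le2$, and $j=1$ if $\theta\ge4/e^2$.

Assume now that $\theta\ge4/e^2$, and write the equation as $z_0^2+\dots+z_k^2+g$, with $g$ of order at least three. Suppose that the quadratic part has rank at most three. Deform it to rank three. Give weight $\frac32$ to $z_0,z_1,z_2$ and weight $1$ to the other variables. The resulting valuation has log discrepancy $n-\frac12$ and volume $\frac89$. So $\theta<\frac89e^{-1/2}<0.54<4/e^2$, a contradiction.

Thus $k\ge3$. Give weight $k/(k-1)$ to $z_0,\dots,z_k$ and weight $1$ to the other variables. This valuation has log discrepancy $n$ and volume $2(1-1/k)^k$. The latter is the density of $Q_k\times\bC^{n-k}$, and $X$ specializes to this cone. By semicontinuity the valuation is therefore the minimizer.

Its associated graded ring is defined by $z_0^2+\dots+z_k^2+g_3$. Here $g_3$ is a cubic form in the other variables, and $g_3=0$ if $k>3$. Scaling those variables is a special degeneration to $Q_k\times\bC^{n-k}$. This cone is Ricci-flat, hence K-polystable. The claim follows from the uniqueness in \cite[Theorem 1.2]{LWX21}.
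\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ci}]
Embed $x\in X$ in a smooth variety of minimal dimension $n+j$, with ideal $I$. By Theorem \ref{t-bounded}, a general Artinian reduction of $\cO_{X,x}$ has length at most $N$, and $j<N$. Since $X$ is Cohen-Macaulay, the Betti numbers $\beta_i$ of $\cO_{X,x}$ over the ambient local ring are the dimensions of the Koszul homology of this reduction. So $\beta_i\le\binom jiN$, and $\beta_1\beta_2<N^5$.

Put $N'=N^5$. A minimal presentation matrix of $I$ has $\beta_1\beta_2$ entries, all vanishing at $x$. Their zero set in $X$ has codimension less than $N'$ at $x$. So it contains smooth points of $X$ in every neighborhood of $x$. At such a point $I$ needs $\beta_1$ generators, because the matrix vanishes there. It also needs exactly $j$ generators, because $X$ is smooth there. Hence $\beta_1=j$, and $X$ is a complete intersection at $x$. Lemma \ref{l-lci} gives the remaining assertions.
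\end{proof}

\begin{proof}[Proof of Corollary \ref{c-SE}]
Apply Theorem \ref{t-ci} to the cone over $Y$, with $\epsilon=4/e^2-\frac12$ and $n\ge N'$. The cone is smooth away from its vertex, so it is $\bC^n$ or $Q_n$, with the standard Reeb vector. The Sasaki-Einstein metric with a given Reeb vector is unique up to automorphisms \cite{NS12}.
\end{proof}

\end{document}
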